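\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\newpar}{\medskip\noindent}

\begin{document}
\title{Non-trivial communication complexity does not imply\\ Tsirelson's bound for the $\mathrm{CHSH}_q$ game}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\bf Summary}\end{center}

\noindent{\small We ask whether the limits on quantum correlations follow from the principle that some functions require much communication. For the CHSH game over a field of $q$ elements, quantum strategies have visibility at most $q^{-1/2}$. We prove that, for every prime power $q\ge223$, noisy Popescu--Rohrlich boxes exceeding this bound leave the communication complexity of the inner product linear. For large $q$ the visibility may be as high as $1/(2e\ln q)$. The parties may open any number of boxes, adaptively and in unrelated orders, and may also use unlimited entanglement in a bounded number of phases. For prime $q$, visibility $O(\sqrt{\ln\ln q/\ln q})$ does make communication complexity trivial, so the threshold is polylogarithmic in $q$. The lower bound applies to every no-signalling box, whatever its number of outputs. It shows that, among boxes with $N$ settings per party, the least visibility at which collapse can occur is $(\ln N)^{-1+o(1)}$. The binary game, $q=2$, remains open.}

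\section{Introduction}

Let Alice and Bob, who are far apart, enter settings $s$ and $t$ from the field $\mathbb F_q$ into the two ends of a box, and receive outputs $\alpha,\beta\in\mathbb F_q$. They win the game $\mathrm{CHSH}_q$ of \cite{BM} if $\alpha+\beta=st$. The {\em noisy $q$-ary Popescu--Rohrlich box} of {\em visibility} $\eta$ has output distribution
\begin{equation}\label{PR}
\Pr(\alpha,\beta\mid s,t)=\frac{\eta}{q}\,\mathbf 1[\alpha+\beta=st]+\frac{1-\eta}{q^2}.
\end{equation}
It wins with probability $1/q+\eta(q-1)/q$, and cannot be used to signal. Bavarian and Shor \cite{BS} proved that no quantum strategy wins with probability above $1/q+(q-1)/q^{3/2}$. A quantum realisation of \eqref{PR} therefore requires
\begin{equation}\label{Ts}
\eta\le q^{-1/2}.
\end{equation}
For $q=2$ this is Tsirelson's bound \cite{Ts}, and we use that name for every $q$.

\newpar One proposed explanation of such bounds is that stronger correlations would make distributed computation too easy. Perfect boxes allow every Boolean function to be computed with a constant amount of communication \cite{vD,Wang}. Brassard {\em et al.} \cite{BBLMTU} showed that, for $q=2$, this {\em collapse} persists for $\eta>\sqrt{2/3}$, and asked whether it persists all the way down to Tsirelson's bound.

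\newpar We answer the $q$-ary form of this question negatively for every $q\ge223$. Write $\eta_q$ for the infimum of the visibilities at which \eqref{PR} causes collapse. We prove that $\eta_q>q^{-1/2}$ for these $q$, and that for large primes
\begin{equation}\label{range}
\frac1{2e\ln q}\;\le\;\eta_q\;\le\;O\!\left(\sqrt{\frac{\ln\ln q}{\ln q}}\right).
\end{equation}
The principle thus tolerates a violation of \eqref{Ts} by a factor of order $\sqrt q/\ln q$, out of a possible $\sqrt q$.

\newpar The usual proof that entanglement does not cause collapse follows a Hilbert space norm which local measurements cannot increase. A box violating \eqref{Ts} can increase that norm, and a protocol may use arbitrarily many boxes. We exploit an additional fact: each party tries only one setting of each box. Suitable weights turn this fact into a gain of a power of $q$ per box, at a cost independent of $q$.

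Section~\ref{model} defines the model. Sections~\ref{weights} and~\ref{trees} develop the weights, and Section~\ref{core} bounds the effect of an arbitrary wiring. The main theorem is in Section~\ref{main}, and is applied in Section~\ref{examples}. After a comparison with earlier work, two constructions show how close it is to optimal.

\section{Boxes and protocols}\label{model}

All alphabets are finite. Alice's {\em record} of a box is the pair $a=(s,\alpha)$, and Bob's is $b=(t,\beta)$.

\begin{definition}{\bf (Box)} A {\em box} is a conditional distribution $P(a,b)=\Pr(\alpha,\beta\mid s,t)$ whose marginal $\mu(a)=\Pr(\alpha\mid s)$ does not depend on $t$, and whose marginal $\nu(b)=\Pr(\beta\mid t)$ does not depend on $s$. Its version of {\em visibility} $\eta\in[0,1]$ is
\[
P_\eta=\mu\nu+\eta Q,\qquad\text{where } Q=P-\mu\nu .
\]
\end{definition}

Let $\A$ and $\B$ be the sets of records of positive marginal probability. For a set $S$ of copies of the box, and $a\in\A^S$, $b\in\B^S$, the symbols $\mu(a)$, $\nu(b)$, $P_\eta(a,b)$ and $Q(a,b)$ denote products over $S$.

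\begin{definition}{\bf (Strength)} The {\em strength} $\gamma$ of $P$ is the largest singular value of the matrix $Q(a,b)/\sqrt{\mu(a)\nu(b)}$, for $a\in\A$, $b\in\B$.
\end{definition}

\noindent{\bf Example (Arbitrary):} Suppose that each party has at most $N$ settings. The form $\sum_{a,b}Q(a,b)\varphi(a)\psi(b)$ is a sum of covariances, one for each $(s,t)$. Each is at most $\|\varphi(s,\cdot)\|_2\|\psi(t,\cdot)\|_2$ in modulus, so $\gamma\le N$ by the Cauchy--Schwarz inequality.

\newpar{\bf Example (Modular):} Let $P$ be \eqref{PR} with $\eta=1$. Expand $\varphi(s,\cdot)$ and $\psi(t,\cdot)$ in the additive characters $\chi$ of $\mathbb F_q$. The same form becomes $\sum_{\chi\ne1}\sum_{s,t}\hat\varphi(s,\chi)\hat\psi(t,\chi)\chi(st)$. Each matrix $(\chi(st))_{s,t}$ with $\chi\neq1$ is $\sqrt q$ times a unitary, so $\gamma=\sqrt q$.

\begin{definition}{\bf (Protocol)} Alice and Bob receive inputs $x$ and $y$. They share randomness, a finite-dimensional quantum state, and finitely many copies of $P_\eta$, divided into $R$ {\em batches}. Each party goes through the batches in turn. Within a batch, the party opens the boxes one at a time, choosing the next box and its setting from all the classical data it holds. Before, between and after the batches, it may make any local quantum operations and measurements, again chosen from its data. Classical messages may be sent at any time. Finally Bob announces a sign.
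\end{definition}

As usual, the probability of a complete run is the product of the factors $P_\eta(a,b)$ for the boxes and the Born probability of the measurement outcomes. Only the messages are charged for. We may assume that both parties open every box, since unwanted outputs can be ignored. Batches serve only to limit the alternation between boxes and quantum operations: {\em every protocol without entanglement has $R=1$.}

\newpar{\bf Example (Crossed):} Alice uses her output from box 1 as her setting for box 2, while Bob does the reverse. This is allowed within one batch. There is then no box which is last for both parties, so we cannot argue by induction on a common order.

\begin{definition}{\bf (Collapse)} The box $P_\eta$ {\em causes collapse} if there is a constant $C$ such that every function $F(x,y)\in\{\pm1\}$, on any finite domain, has a protocol without entanglement which sends at most $C$ bits and errs with probability at most $1/3$ on each input.
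\end{definition}

\section{Weights}\label{weights}

We give the definitions for Alice; those for Bob are the same. A {\em channel} is a function $\lambda\ge0$ on $\A$ such that $\sum_\alpha\lambda(s,\alpha)=1$ for each $s$.

\begin{definition}{\bf (Weight)} A {\em weight} on $S$ is a function $w\ge0$ on $\A^S$ such that, for all channels $(\lambda_i)_{i\in S}$,
\begin{equation}\label{wt}
\sum_{a\in\A^S}w(a)\prod_{i\in S}\lambda_i(a_i)\le1 .
\end{equation}
\end{definition}

The weights form a convex set, which contains a positive constant. We need two further properties.
\begin{itemize}
\item[(W1)] Let $i\notin S$, fix a setting $s$, and let $w^\alpha$ be a weight on $S$ for each $\alpha$. Then $\mathbf 1[s_i=s]\,w^{\alpha_i}(a_S)$ is a weight on $S\cup\{i\}$. To see this, sum \eqref{wt} over $a_S$ first.
\item[(W2)] If $w$ is a weight on $S$, then $\sum_aP_\eta(a,b)w(a)\le\nu(b)$ for all $b\in\B^S$ and $\eta\in[0,1]$. Indeed $a_i\mapsto P_\eta(a_i,b_i)/\nu(b_i)$ is a channel, because the box does not signal.
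\end{itemize}

Fix $\theta\in(0,1)$ and a finite-dimensional Hilbert space $H$, with norm $|\cdot|$. Put
\[
p=\frac2{1+\theta},\qquad \kappa=p-1=\frac{1-\theta}{1+\theta}.
\]
For $\varphi:\A^S\to H$ define
\begin{equation}\label{norm}
\N_S(\varphi)=\inf_w\ \sum_{a\in\A^S}\mu(a)\frac{|\varphi(a)|^2}{w(a)^\theta}.
\end{equation}
The infimum is over weights which are positive wherever $\varphi\ne0$, and terms with $\varphi(a)=0$ are omitted. In particular $\N_\emptyset(\varphi)=|\varphi|^2$.

\begin{lemma}\label{convex}
For every random function $\Phi:\A^S\to H$ taking finitely many values,
\[
\N_S(\E\Phi)+\kappa\,\E\,\N_S(\Phi-\E\Phi)\le\E\,\N_S(\Phi).
\]
\end{lemma}

\begin{proof}
Bonami's two-point inequality \cite{Bo} states that, for real $u,h$ and $1\le p\le2$,
\begin{equation}\label{two}
|u|^2+(p-1)|h|^2\le\left(\frac{|u+h|^p+|u-h|^p}2\right)^{2/p}.
\end{equation}
It also holds for $u,h\in H$. For fixed $|u|$ and $|h|$, the sum $|u+h|^p+|u-h|^p$ is an even concave function of $\mathrm{Re}\langle u,h\rangle$, and so is least when the vectors lie on one real line.

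Let $w_+$ and $w_-$ be admissible in \eqref{norm} for $\varphi+h$ and $\varphi-h$, and put $w=(w_++w_-)/2$. Since $\theta p/(2-p)=1$, H\"older's inequality gives, at each point $a$,
\[
\left(\frac{|\varphi+h|^p+|\varphi-h|^p}2\right)^{2/p}
\le \frac{w^\theta}2\left(\frac{|\varphi+h|^2}{w_+^\theta}+\frac{|\varphi-h|^2}{w_-^\theta}\right).
\]
The weight $w$ is admissible for both $\varphi$ and $h$. Apply \eqref{two}, divide by $w^\theta$, sum against $\mu$, and take the infimum over $w_\pm$. This yields
\begin{equation}\label{mid}
\N_S(\varphi)+\kappa\N_S(h)\le\tfrac12\N_S(\varphi+h)+\tfrac12\N_S(\varphi-h).
\end{equation}

Thus $\N_S$ is midpoint convex. It is locally bounded, as a constant weight shows, and hence convex and continuous. It is also homogeneous of degree two. By \eqref{mid}, the function $g(r)=\N_S(\varphi+rh)-\kappa r^2\N_S(h)$ is therefore convex. Let $L$ be a subgradient of $\N_S$ at $\varphi$. For $0<r\le1$,
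\[
g(1)-g(0)\ge\frac{g(r)-g(0)}r\ge L(h)-\kappa r\N_S(h).
\]
Letting $r\to0$, we obtain $\N_S(\varphi+h)\ge\N_S(\varphi)+L(h)+\kappa\N_S(h)$. Now take $\varphi=\E\Phi$ and $h=\Phi-\E\Phi$, and average.
\end{proof}

The constant $\kappa$ depends neither on $S$ nor on the alphabets. This is what will allow the boxes to have many outputs.

\section{Decision trees}\label{trees}

A deterministic way of opening a set $T$ of boxes is a {\em tree} on $T$. Its root names a box $i$ and a setting $s$, and each output $\alpha$ leads to a tree on $T\setminus\{i\}$. We identify a tree with the set of records $a\in\A^T$ that it can produce. By induction, as in (W1), its indicator is a weight which satisfies \eqref{wt} with equality.

We act on a function of the records by summing out box $i$, or by centring it:
\[
M_i\varphi=\sum_{a_i\in\A}\mu(a_i)\varphi(a_i,\cdot),\qquad
D_i\varphi\big((s,\alpha),\cdot\big)=\varphi\big((s,\alpha),\cdot\big)-\sum_{\alpha'}\mu(s,\alpha')\varphi\big((s,\alpha'),\cdot\big).
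\]

\begin{definition}{\bf (Component)} For $\varphi:\A^T\to H$ and $S\subseteq T$, the {\em component} $\varphi_S:\A^S\to H$ is obtained by applying $D_i$ for each $i\in S$, and $M_i$ for each $i\in T\setminus S$.
\end{definition}

For $\varphi$ on $\A^T$ and $\psi$ on $\B^T$ we then have
\begin{equation}\label{expand}
\sum_{a\in\A^T,\,b\in\B^T}P_\eta(a,b)\langle\varphi(a),\psi(b)\rangle
=\sum_{S\subseteq T}\eta^{|S|}\sum_{a\in\A^S,\,b\in\B^S}Q(a,b)\langle\varphi_S(a),\psi_S(b)\rangle .
\end{equation}
This follows on expanding $\mu\nu+\eta Q$ at each box. Centring changes nothing, because $Q$ sums to zero over either party's output.

\begin{lemma}\label{tree}
If $\varphi:\A^T\to H$ vanishes outside a tree on $T$, then
\[
\sum_{S\subseteq T}\kappa^{|S|}\N_S(\varphi_S)\le\sum_{a\in\A^T}\mu(a)|\varphi(a)|^2 .
\]
\end{lemma}

\begin{proof}
We use induction on $|T|$, the empty case being an equality. Let the root open box $i$ with setting $s$. Put $\varphi^\alpha=\varphi((s,\alpha),\cdot)$, and let $\E$ average over $\alpha$ with law $\mu(s,\cdot)$. For $S\subseteq T\setminus\{i\}$,
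\[
\varphi_S=\E\varphi^\alpha_S,\qquad
\varphi_{S\cup\{i\}}\big((s',\alpha),\cdot\big)=\mathbf 1[s'=s]\,(\varphi^\alpha_S-\varphi_S).
\]
By (W1) we may choose a separate weight for each $\alpha$. Hence
\[
\N_{S\cup\{i\}}(\varphi_{S\cup\{i\}})\le\E\,\N_S(\varphi_S^\alpha-\varphi_S),
\]
and Lemma~\ref{convex} gives
\[
\N_S(\varphi_S)+\kappa\,\N_{S\cup\{i\}}(\varphi_{S\cup\{i\}})\le\E\,\N_S(\varphi^\alpha_S).
\]
Multiply by $\kappa^{|S|}$ and sum over $S$. Each $\varphi^\alpha$ vanishes outside a tree on $T\setminus\{i\}$, so the induction hypothesis completes the proof.
\end{proof}

The induction follows one party's own order, but that order does not appear in the conclusion. We can therefore apply the lemma to Alice and to Bob separately.

\section{The visibility condition}\label{core}

\begin{definition}{\bf (Visibility condition)} The box $P_\eta$ satisfies the {\em visibility condition with exponent $\theta\in(0,1)$} if
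\begin{equation}\label{vis}
\eta\,2^\theta\gamma^{1-\theta}\le\frac{1-\theta}{1+\theta}.
\end{equation}
\end{definition}

The next definition describes a stage of a protocol without messages. The labels $x$ and $y$ will be the parties' classical histories. The projections will describe their measurement outcomes, and the kernel will include the sign to be computed.

\begin{definition}{\bf (Configuration)} A {\em configuration} consists of finite sets of labels $x$ and $y$, positive masses $m_x$ and $m'_y$, orthogonal projections $\Pi_x$ and $\Pi'_y$ on $H$, and a real kernel $Z_{xy}$. We require that every $\Pi_x$ commute with every $\Pi'_y$, and that
\begin{equation}\label{dom}
\sum_y m'_y|Z_{xy}|\,\Pi'_y\le I\quad\text{for all }x,\qquad
\sum_x m_x|Z_{xy}|\,\Pi_x\le I\quad\text{for all }y.
\end{equation}
Its {\em discrepancy} $\Delta$ is the supremum of
\[
\Big|\sum_{x,y}m_xm'_yZ_{xy}\langle u_x,v_y\rangle\Big|
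\]
over $u_x\in\operatorname{Ran}\Pi_x$ and $v_y\in\operatorname{Ran}\Pi'_y$ with $\sum_xm_x|u_x|^2\le1$ and $\sum_ym'_y|v_y|^2\le1$.
\end{definition}

Two operations produce new configurations.

\newpar A {\em measurement} by Alice splits each $\Pi_x$ into mutually orthogonal projections $\Pi_{x,o}$, which commute with Bob's. The new label $(x,o)$ inherits the mass and the kernel of $x$, so \eqref{dom} is preserved. The discrepancy does not increase, since the vectors $u_x=\sum_ou_{x,o}$ give the same value and have $|u_x|^2=\sum_o|u_{x,o}|^2$. Measurements by Bob are treated likewise.

\newpar A {\em wiring} takes a fresh set $T$ of copies of $P_\eta$, and assigns a tree on $T$ to each $x$ and to each $y$. Alice's new labels are the pairs $(x,a)$ with $a$ in the tree of $x$. They have mass $m_x\mu(a)$ and projection $\Pi_x$. Bob's are formed in the same way, and the new kernel is
\[
Z_{xy}\,\frac{P_\eta(a,b)}{\mu(a)\nu(b)}.
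\]
Condition \eqref{dom} is preserved, by (W2) applied to the indicators of the trees.

\begin{lemma}\label{wiring}
Under the visibility condition, a wiring of any number of boxes turns a configuration of discrepancy $\Delta$ into one of discrepancy at most $\Delta^{1-\theta}$.
\end{lemma}

\begin{proof}
Take test vectors $\varphi_x(a)\in\operatorname{Ran}\Pi_x$ and $\psi_y(b)\in\operatorname{Ran}\Pi'_y$ for the new configuration, and extend them by zero outside the trees. Put
\[
U_S^2=\sum_xm_x\N_S(\varphi_{x,S}),\qquad V_S^2=\sum_ym'_y\N_S(\psi_{y,S}).
\]
Lemma~\ref{tree} gives
\begin{equation}\label{UV}
\sum_S\kappa^{|S|}U_S^2\le1,\qquad\sum_S\kappa^{|S|}V_S^2\le1 .
\end{equation}
By \eqref{expand}, the quantity to be bounded is $\sum_S\eta^{|S|}J_S(\varphi_{\cdot,S},\psi_{\cdot,S})$, where
\[
J_S(u,v)=\sum_{x,y}\ \sum_{a\in\A^S,\,b\in\B^S}m_xm'_yZ_{xy}\,Q(a,b)\,\langle u_x(a),v_y(b)\rangle .
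\]
Here $u_x(a)\in\operatorname{Ran}\Pi_x$ and $v_y(b)\in\operatorname{Ran}\Pi'_y$. Write $\|u\|^2=\sum_{x,a}m_x\mu(a)|u_x(a)|^2$, and similarly for $v$. We estimate $J_S$ in two ways.

First, $J_S$ is the tensor product of a form of norm $\Delta$ with $|S|$ forms of norm $\gamma$. Hence
\begin{equation}\label{end0}
|J_S(u,v)|\le\Delta\,\gamma^{|S|}\|u\|\,\|v\|.
\end{equation}

Secondly, let $w_x$ and $w'_y$ be any weights on $S$. We claim that
\begin{equation}\label{end1}
|J_S(\sqrt w\,u,\sqrt{w'}\,v)|\le2^{|S|}\|u\|\,\|v\|.
\end{equation}
For one box, $|Q|\le P+\mu\nu=2P_{1/2}$. Since the projections commute,
\[
\langle u_x(a),v_y(b)\rangle=\langle\Pi'_yu_x(a),\Pi_xv_y(b)\rangle.
\]
By the Cauchy--Schwarz inequality, the left side of \eqref{end1} is thus at most $2^{|S|}\sqrt{\Sigma_1\Sigma_2}$, where
\begin{align*}
\Sigma_1&=\sum_{x,y,a,b}m_xm'_y|Z_{xy}|\,P_{1/2}(a,b)\,w'_y(b)\,|\Pi'_yu_x(a)|^2,\\
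\Sigma_2&=\sum_{x,y,a,b}m_xm'_y|Z_{xy}|\,P_{1/2}(a,b)\,w_x(a)\,|\Pi_xv_y(b)|^2.
\end{align*}
In $\Sigma_1$, sum over $b$ using (W2), and then over $y$ using \eqref{dom}. This gives $\Sigma_1\le\|u\|^2$. Symmetrically $\Sigma_2\le\|v\|^2$, which proves \eqref{end1}.

Now let the weights be admissible for $\varphi_{x,S}$ and $\psi_{y,S}$. Put $u_x=w_x^{-\theta/2}\varphi_{x,S}$ and $v_y=(w'_y)^{-\theta/2}\psi_{y,S}$, omitting points of zero weight. The function
\[
G(z)=\sum_{x,y,a,b}m_xm'_yZ_{xy}\,Q(a,b)\,\big(w_x(a)w'_y(b)\big)^{z/2}\langle u_x(a),v_y(b)\rangle
\]
is entire, and bounded on the strip $0\le\mathrm{Re}\,z\le1$. Imaginary powers of the weights can be absorbed into $u$ and $v$ without changing their norms. So \eqref{end0} bounds $G$ on the line $\mathrm{Re}\,z=0$, and \eqref{end1} bounds it on $\mathrm{Re}\,z=1$. Apply Hadamard's three-lines theorem at $z=\theta$, and take the infimum over the weights, to get
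\[
|J_S(\varphi_{\cdot,S},\psi_{\cdot,S})|\le\Delta^{1-\theta}\big(2^\theta\gamma^{1-\theta}\big)^{|S|}U_SV_S .
\]
By \eqref{vis}, the whole sum is at most $\Delta^{1-\theta}\sum_S\kappa^{|S|}U_SV_S$ in modulus. By \eqref{UV}, this is at most $\Delta^{1-\theta}$.
\end{proof}

\section{Bounding communication}\label{main}

For $F:\mathcal X\times\mathcal Y\to\{\pm1\}$, let $\|F\|$ be the largest singular value of the matrix $F$, divided by $\sqrt{|\mathcal X||\mathcal Y|}$. The inner product $(-1)^{x\cdot y}$ of two $n$-bit strings has $\|F\|=2^{-n/2}$.

\begin{theorem}\label{thm}
Let $P_\eta$ satisfy the visibility condition with exponent $\theta$. Suppose that a protocol with $R$ batches sends at most $C$ bits, and computes $F$ with error probability at most $\varepsilon<1/2$ on uniformly distributed inputs. Then
\[
C\ge(1-\theta)^R\log_2\frac1{\|F\|}+\log_2(1-2\varepsilon).
\]
In particular, without entanglement the inner product needs at least $(1-\theta)n/2-\log_23$ bits at error $1/3$, and $P_\eta$ does not cause collapse.
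\end{theorem}

\begin{proof}
By averaging, fix the classical randomness. There are at most $2^C$ transcripts. For each transcript $\tau$, define a protocol without messages as follows. Each party assumes that its incoming messages are those of $\tau$. If it would itself depart from $\tau$, it records failure and opens its remaining boxes in any fixed way. Let $f_\tau$ be $0$ if Alice fails, and $1$ otherwise. Let $g_\tau$ be $0$ if Bob fails, and his announced sign otherwise.

The runs in which neither party fails are exactly the runs of the original protocol with transcript $\tau$, and they have the same probabilities. Therefore
\begin{equation}\label{sumtau}
1-2\varepsilon\le\sum_\tau\E[Ff_\tau g_\tau].
\end{equation}

Fix $\tau$, and purify the shared state. Realise each local measurement by a unitary followed by the reading of a fresh ancilla, which is not touched again. Let $\Omega\in H$ be the initial vector, including all ancillas. Pulled back to the initial time, the measurement outcomes in a history $x$ of Alice correspond to a projection $\Pi_x$ on her tensor factor. A further measurement splits $\Pi_x$ orthogonally. The same holds for Bob.

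Start with the configuration whose labels are the inputs, with uniform masses, identity projections and $Z=F$. It satisfies \eqref{dom} and has discrepancy $\|F\|$. The protocol applies measurements and $R$ wirings to it. By Lemma~\ref{wiring}, the final discrepancy is at most $\|F\|^{(1-\theta)^R}$.

Both operations preserve the identities $\sum_xm_x\Pi_x=I$ and $\sum_ym'_y\Pi'_y=I$. Hence $u_x=f_\tau(x)\Pi_x\Omega$ and $v_y=g_\tau(y)\Pi'_y\Omega$ are legitimate test vectors for the final configuration. The rule for the probability of a run gives
\[
\E[Ff_\tau g_\tau]=\sum_{x,y}m_xm'_yZ_{xy}\langle u_x,v_y\rangle\le\|F\|^{(1-\theta)^R}.
\]
Substitute in \eqref{sumtau} and take logarithms.
\end{proof}

\noindent{\bf Remark 1:} The boxes need not be identical. The proof is unchanged if each has its own alphabets, strength and visibility, provided that all satisfy \eqref{vis} with the same $\theta$.

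\newpar{\bf Remark 2:} With entanglement, the bound for the inner product is linear for each fixed $R$. It is still $n^{1-o(1)}$ when $R=o(\log n)$.

\section{Examples}\label{examples}

{\bf Example (Just beyond Tsirelson's bound):} For the box \eqref{PR} we have $\gamma=\sqrt q$. With $\theta=1/10$, condition \eqref{vis} reads
\[
\eta\le q^{-1/2}\cdot\frac9{11}\left(\frac{\sqrt q}2\right)^{1/10}.
\]
For $q\ge223$ we have $\frac1{10}\ln(\sqrt q/2)>0.2010>\ln(11/9)$, so the right side exceeds $q^{-1/2}$. Thus $\eta_q>q^{-1/2}$ for every prime power $q\ge223$. At the displayed visibility, and with $R=1$, the inner product still needs $0.45\,n-O(1)$ bits.

\newpar{\bf Example (Far beyond Tsirelson's bound):} Suppose that $\gamma\le\Gamma$ with $\Gamma>e$, and take $1-\theta=1/\ln\Gamma$. Then $2^\theta\gamma^{1-\theta}\le2e$ and $\kappa\ge1/(2\ln\Gamma)$. Condition \eqref{vis} therefore holds whenever
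\[
\eta\le\frac1{4e\ln\Gamma}.
\]
Taking $\Gamma=\sqrt q$ gives the lower bound in \eqref{range}, for every prime power $q\ge8$. Taking $\Gamma=N\ge3$ shows that no box with $N$ settings per party causes collapse at visibility $\eta\le1/(4e\ln N)$, whatever its outputs.

\section{Relations with previous work}

The collapse caused by perfect boxes is due to van Dam \cite{vD}, and was extended to prime alphabets by Wang \cite{Wang}. The method of recursive bias amplification, which we use in the next two sections, is that of Brassard {\em et al.} \cite{BBLMTU}. Further collapsing binary boxes are described in \cite{BBP}. For $q=2$, Mori \cite{Mori} and Shutty, Wootters and Hayden \cite{SWH} showed that certain classes of amplifiers and formulas cannot improve on $\sqrt{2/3}$. Those results restrict the form of the protocol. Theorem~\ref{thm} covers all wirings, but does not go beyond \eqref{Ts} at $q=2$.

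\newpar Linear lower bounds for the inner product are known with entanglement \cite{CvDNT,LS}, and almost quantum correlations are known not to cause collapse \cite{NGHA}. Our discrepancy, and its behaviour under measurements, are a version of the Hilbert space argument used in that literature. We know of no published result excluding collapse for a box that violates \eqref{Ts}. By contrast, \eqref{Ts} does follow from a form of information causality \cite{BS}. Wirings in unrelated orders were analysed by Beigi and Gohari \cite{BG}, who proved that maximal correlation and the hypercontractivity ribbon are monotone under them.

\newpar The analytic ingredients are classical. The components are those of Efron and Stein \cite{ES}, with the settings retained. The functional \eqref{norm} is the square of a Calder\'on product norm, of the kind studied by Pisier \cite{Pi79}. Lemma~\ref{convex} is an instance of the uniform convexity of $p$-convex, $2$-concave lattices \cite{Fi}, and its iteration along a tree is the idea behind martingale cotype \cite{Pi75}. The three-lines step is interpolation with change of measure \cite{SW}. What we add is the class of weights \eqref{wt}. It is closed under adaptive choice of box and setting, and no-signalling controls its pairing with the other party's weights.

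\section{Illustrative construction: prime fields collapse at polylogarithmic visibility}\label{prime}

\begin{theorem}\label{up1}
Let $\ell\ge5$ be an integer, and let $q\ge100\,\ell^2(8\ell)^{\ell^2}$ be prime. Then \eqref{PR} causes collapse whenever $\eta\ge5/\ell$.
\end{theorem}

The largest admissible $\ell$ is asymptotic to $\sqrt{2\ln q/\ln\ln q}$. This gives the upper bound in \eqref{range}.

\begin{proof}
A {\em $\rho$-pair} consists of two uniform signs, one held by each party, whose product has mean $\rho$. Let Alice's input range over $\mathcal X$, and let the parties share a uniform guess $x^*$ and a uniform sign $\sigma$. Alice outputs $\sigma$ if $x=x^*$, and an independent sign otherwise. Bob outputs $\sigma F(x^*,y)$. This gives a $\rho$-pair with $\rho=F(x,y)/|\mathcal X|$.

Suppose that some wiring turns a fixed number of independent $\rho$-pairs into one $\Psi(\rho)$-pair, where $\Psi$ is an odd polynomial with $\Psi'(0)>1$. There are then $\rho_0,\delta>0$, independent of $F$, such that $\Psi(\rho)\ge(1+\delta)\rho$ on $[0,\rho_0]$. Iterate the wiring until $|\rho|\ge\rho_0$. The number of iterations does not depend on the inputs, and the sign of $\rho$ remains $F(x,y)$. Alice now sends her halves of $O(\rho_0^{-2})$ independent such pairs, and Bob takes a majority vote. So it suffices to find such a wiring.

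Put $k=\ell^2$ and $L=8\ell$, and let $c_j$ be an integer nearest to $qL^{-j-1}$. Given pairs $(\sigma_i,\tau_i)$ for $1\le i\le k$, the parties enter into one box the residues modulo $q$ of the integers
\[
s=\sum_i\sigma_iL^i,\qquad t=\sum_j\tau_jc_j .
\]
Alice outputs a random sign of mean $\cos(2\pi\alpha/q)$, and Bob one of mean $\sin(2\pi\beta/q)$. These signs are uniform, and given $s,t$ their product has mean $(\eta/2)\sin(2\pi st/q)$.

The input pairs have density $\prod_i(1+\rho\sigma_i\tau_i)$ with respect to independent uniform signs. Reversing all the $\sigma_i$ shows that $\Psi$ is odd. With $V=\sum_i\sigma_i\tau_i$, and expectation under independent uniform signs,
\[
\Psi'(0)=\frac\eta2\,\E\big[V\sin(2\pi st/q)\big].
\]
Now $st/q=\sum_{i,j}\sigma_i\tau_jL^{i-j-1}+r_0$, where $|r_0|\le kL^k/q\le1/100$. The terms with $i>j$ are integers, and those with $i=j$ sum to $V/L$. Those with $i<j$ are orthogonal, and their sum $r_1$ satisfies
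\[
\E r_1^2\le\frac{k}{L^2(L^2-1)}<0.004^2 .
\]
Put $\omega=2\pi/L=\pi/(4\ell)$. Since $\E V^2=\ell^2$ and the sine is $1$-Lipschitz,
\[
\E\big[V\sin(2\pi st/q)\big]\ge\E[V\sin\omega V]-2\pi(0.014)\ell
\ge k\sin\omega\,\cos^{k-1}\omega-0.09\,\ell .
\]
Here $k\sin\omega\ge0.77\,\ell$, and $\cos^{k-1}\omega\ge1-k\omega^2/2>0.69$. Hence $\Psi'(0)\ge0.22\,\eta\ell>1$.
\end{proof}

\section{Illustrative construction: the logarithm cannot be removed}

For general boxes the bound $1/(4e\ln N)$ is optimal up to a factor $O(\ln\ln N)$. The reason is that a long output can carry a check symbol, which lets the next box disregard most of the failures.

\begin{theorem}\label{up2}
Let $M\ge2$ be an integer and $N=(2M)^{9M}$. Some box with $N$ settings per party causes collapse at visibility $\eta=1/M\le9\ln\ln N/\ln N$.
\end{theorem}

\begin{proof}
Let $\mathcal G$ be the group $\{\pm1\}\times\mathbb Z_M$. A {\em $\rho$-symbol} is a pair of elements of $\mathcal G$, one held by each party, whose product has the following law. With probability $\eta$ it is $(z,0)$, for a sign $z$ of mean $\rho$; otherwise it is uniform. With shared randomness, a $\rho$-pair yields a $\rho$-symbol. Conversely the first coordinates of a $\rho$-symbol, multiplied by a shared uniform sign, form an $\eta\rho$-pair. By the iteration of Section~\ref{prime}, it suffices to amplify symbols.

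Put $k=9M$, and let the settings be $s,t\in\mathcal G^k$. Let $\xi_i$ be the first coordinate of $s_it_i$ if the second coordinate is zero, and let $\xi_i=0$ otherwise. Put $V=\sum_i\xi_i$. The box $P$ outputs uniform elements of $\mathcal G$ whose product is $(\operatorname{sgn}V,0)$, with a fair sign when $V=0$. Its marginals are uniform, so it does not signal.

The box $P_\eta$ turns $k$ independent $\rho$-symbols into a $\Psi(\rho)$-symbol, where $\Psi(\rho)=\Pr(V>0)-\Pr(V<0)$. We have
\[
\Pr(\xi_i=\pm1)=\frac{d\pm\eta\rho}2,\qquad d=\eta+\frac{1-\eta}M\in[\eta,2\eta].
\]
So $\Psi$ is an odd polynomial, and $\Psi'(0)=(\eta/d)\,\E|V|$, with expectation at $\rho=0$. There $\E V^2=kd\ge1$ and $\E V^4\le kd+3(kd)^2\le4(kd)^2$. H\"older's inequality gives
\[
\E|V|\ge\frac{(\E V^2)^{3/2}}{(\E V^4)^{1/2}}\ge\frac{\sqrt{kd}}2 .
\]
Therefore $\Psi'(0)\ge\sqrt{k\eta/8}=3/\sqrt8>1$.
\end{proof}

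Other values of $N$ are covered by duplicating settings. Together with Section~\ref{examples}, this places the least collapsing visibility for $N$ settings between $1/(4e\ln N)$ and $(9+o(1))\ln\ln N/\ln N$.

\section{Discussion}

The correlations obtained by wiring the boxes of Section~\ref{examples} form a set closed under wirings, in which communication complexity is non-trivial and Tsirelson's bound for $\mathrm{CHSH}_q$ fails. Non-trivial communication complexity therefore cannot, by itself, account for that bound. For large prime fields the two thresholds are not even of comparable size: one is a power of $q$, and the other lies between two powers of $\ln q$.

\newpar Three questions are left unsettled. The first concerns fields with fewer than 223 elements, and above all the original case $q=2$. Condition \eqref{vis} improves on \eqref{Ts} only when $q>4e^4$, because for smaller fields the gain from the weights does not pay for the constant in Lemma~\ref{convex} and the factor $2$ in \eqref{end1}. The second is the gap between the two sides of \eqref{range}. The third is whether the dependence on $R$ can be removed. Our bound allows unlimited adaptivity among the boxes and unlimited entanglement, but it weakens each time the parties alternate between the two.

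\end{document}
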